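\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}\newcommand{\Proj}{\mathbb{P}}\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}

\title{The smallest point on a random conic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine the limiting distribution of the height of the smallest rational point on a random soluble plane conic over $\Q$. After multiplication by Peyre's constant it is exponential. More generally, the rational points converge to a Poisson process governed by the Tamagawa measure, and Manin's asymptotic formula takes hold as soon as its main term is large. The proof uses adelic harmonic analysis on the universal torsor of the conic.
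\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a Fano variety of Picard rank one over $\Q$ with a rational point, and let $H$ be an anticanonical height. According to Manin and Peyre \cite{Pey}, the number of rational points of height at most $B$ outside a thin set should be asymptotic to $c(X)B$, for an explicit constant $c(X)$. This suggests that the first point has height roughly $1/c(X)$.

Elsenhans and Jahnel \cite{EJ1,EJ2} asked how far this is true. They found a strong numerical correlation between the two quantities for diagonal hypersurfaces, but also proved that the product of $c(X)$ and the least height is unbounded. The problem is therefore a statistical one: how is this product distributed in a family? If rational points behave like independent rare events, the answer should be the exponential distribution. To our knowledge no limit law has been proved for the family of Fano hypersurfaces of any given dimension and degree at least two.

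We solve this problem for plane conics. The \emph{discriminant} $\Delta(Q)$ of a ternary form $Q=\sum_{i\le j}q_{ij}x_ix_j$ is half the determinant of its Hessian. We call $Q$ \emph{admissible} if its coefficients are coprime integers, $\Delta(Q)>0$, and the conic $C_Q=\{Q=0\}$ has a rational point. Every smooth conic with a rational point is defined by exactly one admissible form. Let $\mathcal F(A)$ be the set of admissible forms with $\max|q_{ij}|\le A$.

Fix a norm on $\R^3$, and put $H(x)=\|x\|$ for a primitive vector $x\in\Z^3$. Write
\[
N_Q(B)=\#\{x\in C_Q(\Q):H(x)\le B\},\qquad c(Q)=\lim_{B\to\infty}N_Q(B)/B .
\]
Thus $c(Q)$ is Peyre's constant. Let $H_{\min}(Q)$ be the least height of a point of $C_Q(\Q)$.

\begin{theorem}\label{thm:least}
For every $t\ge0$ we have
\[
\lim_{A\to\infty}\frac{\#\{Q\in\mathcal F(A):c(Q)H_{\min}(Q)>t\}}{\#\mathcal F(A)}=e^{-t}.
\]
\end{theorem}

\subsection{Small points}
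Cassels \cite{Cas} proved that $H_{\min}(Q)\ll A$ for $Q\in\mathcal F(A)$, and this is sharp in the worst case. For random Fano hypersurfaces, Le Boudec \cite{LB} proved the expected lower bound for the least height. Browning, Le Boudec and Sawin \cite{BLS} proved an upper bound which matches it up to a logarithmic factor, except for cubic surfaces. These results allow an exceptional set of density zero among all hypersurfaces. They therefore say nothing about soluble conics, since
\begin{equation}\label{eq:size}
\#\mathcal F(A)\asymp A^6/\sqrt{\log A}
\end{equation}
by work of Serre \cite{Ser} and Hooley \cite{Hoo}.

For an individual conic, Heath-Brown \cite{HB} divided the rational points into classes, each parametrized by a plane lattice, and used this to study where the asymptotic behaviour of $N_Q(B)$ begins. Such a decomposition is also our starting point. At the scale of Theorem \ref{thm:least}, however, almost every class is empty, and what matters is their joint distribution.

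\subsection{Main results}
Theorem \ref{thm:least} follows from a description of all the small points, together with their real and $p$-adic positions. Fix an integer $q\ge1$. Ordered by height, the points of $C_Q(\Q)$ equidistribute in $\Proj^2(\R)\times\Proj^2(\Z/q\Z)$ with respect to a probability measure $\tau_Q$, the image of the normalized Tamagawa measure. By a \emph{test function} we mean a continuous compactly supported function
\[
f:[0,\infty)\times\Proj^2(\R)\times\Proj^2(\Z/q\Z)\to[0,1].
\]
For such an $f$ put
\[
\mathcal D_f(Q)=\prod_{x\in C_Q(\Q)}\bigl(1-f(c(Q)H(x),x,x\bmod q)\bigr)-\exp\Bigl(-\int f\,dt\,d\tau_Q\Bigr).
\]
The second term is the expected value of the product for a Poisson process of intensity $dt\,d\tau_Q$. Expectations of such products characterize convergence in law of point processes.

\begin{theorem}\label{thm:poisson}
For every test function $f$ and every continuous function $\Theta$ on $[-1,1]^6\times(\Z/q\Z)^6$ we have
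\[
\lim_{A\to\infty}\frac1{\#\mathcal F(A)}\sum_{Q\in\mathcal F(A)}\Theta(Q/A,Q\bmod q)\,\mathcal D_f(Q)=0 .
\]
In particular, the numbers $c(Q)H(x)$, for $x\in C_Q(\Q)$, converge in law to a Poisson process of intensity one on $[0,\infty)$.
\end{theorem}

Our next result concerns all heights at once. For most conics, the error in Manin's formula is controlled by the main term alone.

\begin{theorem}\label{thm:uniform}
For every $\varepsilon>0$ there is a $C>0$ with the following property. If $A$ is large, then all but $\varepsilon\#\mathcal F(A)$ of the forms $Q\in\mathcal F(A)$ satisfy
\begin{equation}\label{eq:uniform}
|N_Q(B)-c(Q)B|\le C\bigl(1+c(Q)B\bigr)^{11/12}\qquad\text{for all }B>0 .
\end{equation}
\end{theorem}

We also find that the smallest point typically lies below Cassels' bound by a fixed power of $\log A$. Let $\omega(n)$ be the number of prime divisors of $n$.

\begin{corollary}\label{cor:size}
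For every $\varepsilon>0$ there is a $C>0$ such that, if $A$ is large, all but $\varepsilon\#\mathcal F(A)$ of the forms $Q\in\mathcal F(A)$ satisfy
\[
C^{-1}A\,2^{-\omega(\Delta(Q))}\le H_{\min}(Q)\le CA\,2^{-\omega(\Delta(Q))}.
\]
For almost all $Q\in\mathcal F(A)$ we have $H_{\min}(Q)=A(\log A)^{-\frac12\log2+o(1)}$.
\end{corollary}

No average over the discriminant is needed for the Poisson law. Let $\mathcal V$ be the space of indefinite real ternary forms of discriminant $1$.

\begin{theorem}\label{thm:fixed}
Let $\Delta_i\to\infty$ be squarefree, and let $w\in C_c(\mathcal V)$ be non-negative and non-zero. Choose an admissible form $Q$ of discriminant $\Delta_i$ with probability proportional to $w(\Delta_i^{-1/3}Q)$. The numbers $c(Q)H(x)$ converge in law to a Poisson process of intensity one if and only if $\omega(\Delta_i)\to\infty$.
\end{theorem}

\subsection{Methods}
The universal torsor of a soluble conic is the punctured plane, and the height is given by a norm-like function on this plane at each place. Moving these functions by a random element of $\SL_2(\A)/\SL_2(\Q)$ turns the rational points into a point process.

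If $p$ exactly divides $\Delta(Q)$, the conic reduces to two lines, and the $p$-adic function is the minimum of two norms. These belong to adjacent vertices of the tree of $\SL_2(\Q_p)$. The process then splits into two halves, which are almost independent by the bounds towards the Ramanujan conjecture. Repeating this at many primes gives a superposition of many sparse and almost independent processes. This is the setting of the classical Poisson limit theorem for superpositions \cite{Gri}, and we prove the version we need in \S3. Independence of several lattices was exploited in another context by Marklof and Str\"ombergsson \cite{MSt}. A Poisson law caused by many prime factors also occurs for lattice points on circles, in work of Kurlberg and Lester \cite{KL}.

Restricting the coefficients of $Q$ to a box introduces a weight on $\SL_3(\Z)\backslash\SL_3(\R)$. In \S4 we show that the process is asymptotically independent of this weight. The argument is a direct form of the disjointness of Bernoulli systems from systems of entropy zero \cite{Fur}. In \S5 we sum over the classes of forms.

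Reducible reduction is a condition of codimension one for conics, and of higher codimension for other Fano hypersurfaces. Our method does not give a limit law for them.

\subsection{Conventions and notations}
We write the discriminant of an admissible form as $\Delta=NR$, where $N$ is the product of the primes dividing $\Delta$ exactly once. So $R$ is powerful and coprime to $N$. A \emph{class} is an $\SL_3(\Z)$-orbit of admissible forms. The maximum norm on $\Q_p^n$ is $\|\cdot\|_p$.

We give $\R^2/\pm1$ the measure $d\xi$ which assigns to the image of a symmetric set the area of that set. Expectations $\E$ and variances are taken over $\SL_2(\A)/\SL_2(\Q)$ with its invariant probability measure. The subgroup of upper triangular matrices in $\SL_2$ is $P$, and $U$ is its unipotent radical.

\section{Preliminaries}
\subsection{Parametrizing a conic}
Put $Q_0=xz-y^2$ and $\varphi_0(v)=(v_1^2,v_1v_2,v_2^2)$. Define $\iota:\SL_2\to\SO(Q_0)$ by $\varphi_0(gv)=\iota(g)\varphi_0(v)$, and let $G_0=\iota(\SL_2(\R))$. This is the identity component of $\SO(Q_0)(\R)$, and the other component contains $\operatorname{diag}(-1,1,-1)$.

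A \emph{frame} of an admissible form $Q$ is a matrix $m\in\SL_3(\R)$ with $Q\circ m=\Delta^{1/3}Q_0$. The frames of $Q$ form a coset of $\SO(Q_0)(\R)$. A frame determines $Q$, since $Q$ is primitive.

\begin{lemma}\label{lem:param}
Every frame of $Q$ lies in $\Delta^{-1/3}MG_0$ for an integral matrix $M$ with $\det M=\Delta$ and $Q\circ M=\Delta Q_0$, such that $\varphi=M\varphi_0$ has the following properties for primitive $v\in\Z_p^2$.
\begin{enumerate}
\item We have $|\Delta|_p\le\|\varphi(v)\|_p\le1$.
\item If $p\mid N$, then $\|\varphi(v)\|_p$ is $1$ when $p\nmid v_2$ and $p^{-1}$ when $p\mid v_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Move a primitive zero to $e_1$, and its tangent line to $z=0$, by an element of $\SL_3(\Z)$. Then
\begin{equation}\label{eq:normal}
Q=bxz+ay^2+a'yz+a''z^2,\qquad\Delta=-ab^2 .
\end{equation}
The matrix $M$ with rows $(-a,-a',-a'')$, $(0,b,0)$, $(0,0,b)$ satisfies both identities. Part (1) holds because $\varphi_0(v)$ is primitive and $\Delta M^{-1}$ is integral. If $p\mid N$, then $p\mid a$ and $p\nmid b$. So $\varphi(v)\equiv0\bmod p$ exactly when $p\mid v_2$, and (2) follows from (1). For the other component of the set of frames use $M\operatorname{diag}(-1,1,-1)$, which replaces $\varphi(v)$ by $-\varphi(v_1,-v_2)$.
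\end{proof}

\subsection{Spectral theory}
We use two standard facts about $L^2(\SL_2(\A)/\SL_2(\Q))$. Let $K_p^0$ and $K_p^1$ be the stabilizers in $\SL_2(\Q_p)$ of the lattices $L_p^0=\Z_p^2$ and $L_p^1=\Z_p\oplus p\Z_p$.

\begin{lemma}\label{lem:gap}
Let $F_0,F_1$ be real square-integrable functions, left invariant under $K_p^0$ and $K_p^1$ respectively. Then
\[
|\E(F_0F_1)-\E F_0\,\E F_1|\le2p^{-1/4}(\Var F_0\cdot\Var F_1)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $\mathsf P_j$ be the operator of averaging over $K_p^j$, acting on functions of mean zero. We must bound $\|\mathsf P_1\mathsf P_0\|=\|\mathsf P_0\mathsf P_1\mathsf P_0\|^{1/2}$. The operator $\mathsf P_0\mathsf P_1\mathsf P_0$ is the Hecke operator given by two steps of the simple random walk on the tree. On the spherical representation with parameter $s$ it has eigenvalue $p(p^s+p^{-s})^2/(p+1)^2$, where the tempered representations have $\operatorname{Re}s=0$. The continuous spectrum is tempered and the residual spectrum consists of the constants. On the cuspidal spectrum $|\operatorname{Re}s|\le1/4$, by Gelbart and Jacquet \cite{GJ}. Hence the norm is at most $4p^{-1/2}$.
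\end{proof}

\begin{lemma}\label{lem:eis}
Let $\Psi$ be integrable and square-integrable on $\SL_2(\A)/U(\A)P(\Q)$. Put $\theta_\Psi(g)=\sum_{\gamma\in\SL_2(\Q)/P(\Q)}\Psi(g\gamma)$. Then $\Var\theta_\Psi\le2\,\E\theta_{|\Psi|^2}$.
\end{lemma}
\begin{proof}
For smooth compactly supported $\Psi$ we use the inner product formula for incomplete Eisenstein series on a congruence quotient; see \cite[Chs.~6, 7 and 11]{Iwa}. The only pole of the scattering matrix to the right of the critical line is at $1$, and it contributes $|\E\theta_\Psi|^2$ to $\E|\theta_\Psi|^2$. Two terms remain. The first is $\|\Psi\|_2^2=\E\theta_{|\Psi|^2}$. The second pairs the Mellin transform of $\Psi$ on the critical line with its reflection through the scattering matrix. That matrix is unitary there, so this term has absolute value at most $\|\Psi\|_2^2$. The general case follows by approximation and Fatou's lemma.
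\end{proof}

\subsection{Closed orbits}
The following is a case of the theorem of Mozes and Shah \cite{MS}, combined with the non-divergence theorem of Dani and Margulis. An effective version is proved in \cite{EMV}.

\begin{theorem}\label{thm:MS}
Let $\Gamma\subset\SL_3(\Z)$ be a congruence subgroup. The invariant probability measures on a sequence of distinct closed $G_0$-orbits of finite volume in $\Gamma\backslash\SL_3(\R)$ converge to the Haar probability measure.
\end{theorem}

\section{Point processes on the universal torsor}
In this section we fix $Q$ and $\varphi$ as in Lemma \ref{lem:param}. Put $\mathcal E=(\R^2/\pm1)\times\Proj^2(\Z/q\Z)$. We call the second coordinate the \emph{mark}.

\subsection{The process}
\begin{construction}\label{con:process}
Put $n_p(v)=\|\varphi(v)\|_p^{1/2}$, so that $n_p(tv)=|t|_pn_p(v)$. For $g\in\SL_2(\A)$ and $[v]\in\Proj^1(\Q)$ define
\[
\xi(g,v)=\pm\Bigl(\prod_pn_p(g_pv)\Bigr)g_\infty v\in\R^2/\pm1 .
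\]
By the product formula this depends only on $[v]$. Its mark is the reduction modulo $q$ of the point $([\varphi(g_pv)])_{p\mid q}$. Let $\Pi(g)$ be the multiset in $\mathcal E$ obtained as $[v]$ runs over $\Proj^1(\Q)$. It depends only on $g\SL_2(\Q)$.
\end{construction}

The vector $\varphi(\xi(1,v))$ is a primitive integral zero of $Q$. Thus $\Pi(1)$ is a copy of $C_Q(\Q)$.

Let $\sigma_p$ be the mean of $n_p^{-2}$ over the primitive vectors of $\Z_p^2$, and put $\lambda=\frac3{\pi^2}\prod_p\sigma_p$. Lemma \ref{lem:param} gives $\sigma_p=2p/(p+1)$ for $p\mid N$, and $1\le\sigma_p\le|R|_p^{-1}$ otherwise. Hence
\begin{equation}\label{eq:lambda}
\frac1{\kappa(N)}\le\frac{\pi^2}3\lambda\le\frac R{\kappa(N)},\qquad\text{where }\kappa(N)=\prod_{p\mid N}\frac{p+1}{2p}.
\end{equation}
Choose a primitive vector $v\in\widehat\Z^2$ with density proportional to $D(v)=\prod_pn_p(v)^{-2}$, and let $\varpi$ be the law of its mark.

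\begin{lemma}\label{lem:intensity}
For measurable $u\ge0$ on $\mathcal E$ we have
\[
\E\sum_{\Pi}u=\lambda\int u\,d\xi\,d\varpi .
\]
Moreover, let $W\subset\R^2/\pm1$ be bounded and Jordan measurable. The number of points of $\Pi(1)$ in $TW$ with mark $e$ is $(\lambda\varpi(e)\area(W)+o(1))T^2$ as $T\to\infty$.
\end{lemma}
\begin{proof}
We may choose $g_\infty$ in a fundamental domain for $\SL_2(\Z)$ and, independently, $g_f\in\SL_2(\widehat\Z)$. Each point of $\Proj^1(\Q)$ has two primitive representatives $v\in\Z^2$. For each of them $g_fv$ is uniformly distributed among the primitive vectors of $\widehat\Z^2$. Averaging over $g_f$ therefore gives $\frac12\sum_v\tilde u(g_\infty v)$, for a single function $\tilde u$ with $\int_{\R^2}\tilde u=\prod_p\sigma_p\int u\,d\xi\,d\varpi$. By Siegel's formula \cite{Sie}, the mean of $\sum_v\tilde u(g_\infty v)$ over $g_\infty$ is $\zeta(2)^{-1}\int\tilde u$. This proves the first statement.

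For primitive $v\in\Z^2$ we have $\xi(1,v)=\pm D(v)^{-1/2}v$. Both $D(v)$ and the mark depend only on $v$ modulo $q\Delta$. The second statement follows by counting primitive vectors in residue classes.
\end{proof}

\subsection{Splitting at a prime}
For $p\mid N$ define
\[
n_p^0(v)=\|v\|_p,\qquad n_p^1(v)=\max(p^{-1/2}|v_1|_p,\,p^{1/2}|v_2|_p).
\]
The function $n_p^j$ is invariant under $K_p^j$. Lemma \ref{lem:param}(2) says that
\begin{equation}\label{eq:min}
n_p=\min(n_p^0,n_p^1).
\end{equation}
A proportion $1/(p+1)$ of the primitive vectors have $p\mid v_2$. So both $(n_p^0)^{-2}$ and $(n_p^1)^{-2}$ have mean $1$.

Let $S$ be a set of $J$ primes which divide $N$ but not $q$. For $\epsilon\in\{0,1\}^S$, define $\xi_\epsilon$ and $\Pi_\epsilon$ by using $n_p^{\epsilon_p}$ in place of $n_p$ for $p\in S$ in Construction \ref{con:process}. By \eqref{eq:min} there is an inclusion of multisets
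\begin{equation}\label{eq:dominate}
\Pi\subset\Pi^+:=\bigsqcup_\epsilon\Pi_\epsilon .
\end{equation}
The proof of Lemma \ref{lem:intensity} shows that $\Pi_\epsilon$ has intensity $2^{-J}\lambda^+d\xi\,d\varpi$, where $\lambda^+=\lambda\prod_{p\in S}(1+1/p)$.

\begin{lemma}\label{lem:pairs}
Let $\nu_\epsilon$ be the number of points of $\Pi_\epsilon$ with $|\xi|\le\rho$. Then
\[
\E\,\nu_\epsilon(\nu_\epsilon-1)\le4R\,2^{\omega(N)-J}\rho^2\,\E\nu_\epsilon .
\]
\end{lemma}
\begin{proof}
Extend $\epsilon$ to a family $\delta=(\delta_p)$ of zeros and ones indexed by all primes, with $\delta_p=0$ for $p\nmid N$. There are $2^{\omega(N)-J}$ extensions. Put
\[
\Lambda_\delta(g)=\Bigl(\prod_{\delta_p=1}p^{-1/2}\Bigr)g_\infty\{w\in\Q^2:g_pw\in L_p^{\delta_p}\text{ for all }p\}.
\]
This lattice has covolume one. Its primitive vectors on the line $\R g_\infty v$ are
\[
\pm\Bigl(\prod_pn_p^{\delta_p}(g_pv)\Bigr)g_\infty v ,
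\]
where $n_p^0=\|\cdot\|_p$ for every $p$. For $p\nmid N$ we have $n_p\ge|R|_p^{1/2}n_p^0$. Combining this with \eqref{eq:min}, we see that if $|\xi_\epsilon(g,v)|\le\rho$, then some $\Lambda_\delta(g)$ has a non-zero vector of length at most $\rho'=\rho\sqrt R$ on that line.

Fix $\delta$. Consider the pairs $([v],w)$ with $|\xi_\epsilon(g,v)|\le\rho$, where $w\in\Lambda_\delta(g)\setminus\R g_\infty v$ and $|w|\le\rho'$. It suffices to show that their expected number is at most $4\rho'^2\E\nu_\epsilon$.

Unfolding the sum over $[v]$ gives an integral over $\SL_2(\A)/P(\Q)$, with $v=e_1$. This space fibres over $\SL_2(\A)/U(\A)P(\Q)$ with fibre $U(\A)/U(\Q)$, and $\xi_\epsilon(g,e_1)$ is constant on each fibre. So it is enough to bound the mean number of $w$ on a fibre by $4\rho'^2$. The measure on the fibre is $U(\R)$-invariant, and we may bound the long-time average along each $U(\R)$-orbit instead.

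Along such an orbit, $\Lambda_\delta$ is sheared parallel to $g_\infty e_1$. Let $r$ be the length of its primitive vector in that direction. The vectors $w$ lie on parallel lines at distances $|k|/r$, for integers $k\ne0$, and have spacing $r$ on each line. The shear translates each of these lines along itself at a constant non-zero speed. Each line therefore carries on average at most $2\rho'/r$ points of the disc $|w|\le\rho'$. At most $2\rho'r$ of the lines meet the disc, which gives the bound $4\rho'^2$.
\end{proof}

\subsection{The Poisson approximation}
\begin{proposition}\label{prop:poisson}
Let $u:\mathcal E\to[0,1]$ be measurable and supported in $|\xi|\le\rho$, and put $\mu=\lambda\pi\rho^2$. If $k=\omega(N)$ is large in terms of $q$, then
\[
\E\prod_\Pi(1-u)=\exp\Bigl(-\lambda\int u\,d\xi\,d\varpi\Bigr)+O\Bigl(\frac{\mu\log k}{k^{1/4}}+\frac{\mu^2R}k\Bigr),
\]
with an absolute implied constant.
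\end{proposition}
\begin{proof}
Let $S=\{p_1,\dots,p_J\}$ consist of the $J=\lceil2\log_2k\rceil$ largest prime factors of $N$. They exceed $k/2$, so they do not divide $q$, and
\[
\eta:=\sum_{p\in S}p^{-1/4}\ll k^{-1/4}\log k .
\]
In particular $\lambda^+=\lambda(1+O(\eta))$. We will repeatedly use the inequality $|\prod a_i-\prod b_i|\le\sum|a_i-b_i|$ for $a_i,b_i\in[0,1]$. By this and \eqref{eq:dominate}, replacing $\Pi$ with $\Pi^+$ changes the expectation by at most $(\lambda^+-\lambda)\int u\,d\xi\,d\varpi\ll\eta\mu$.

For $\alpha\in\{0,1\}^j$ with $0\le j\le J$, put
\[
Z_\alpha=\prod_{\epsilon\text{ beginning with }\alpha}\ \prod_{\Pi_\epsilon}(1-u).
\]
As $0\le Z_\alpha\le1$, we have
\[
\Var Z_\alpha\le\E(1-Z_\alpha)^2\le\E(1-Z_\alpha)\ll2^{-j}\mu .
\]
If $j<J$, then $Z_\alpha=Z_{\alpha0}Z_{\alpha1}$. The two factors are invariant under $K_{p_{j+1}}^0$ and $K_{p_{j+1}}^1$ respectively. Lemma \ref{lem:gap} gives
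\[
|\E Z_\alpha-\E Z_{\alpha0}\,\E Z_{\alpha1}|\ll p_{j+1}^{-1/4}\,2^{-j}\mu .
\]
Sum this over the $2^j$ values of $\alpha$, and then over $j$. We obtain
\begin{equation}\label{eq:factor}
\E\prod_{\Pi^+}(1-u)=\prod_{\epsilon\in\{0,1\}^J}\E Z_\epsilon+O(\eta\mu).
\end{equation}

It remains to evaluate the factors. Inclusion--exclusion gives
\[
0\le Z_\epsilon-1+\sum_{\Pi_\epsilon}u\le\tfrac12\nu_\epsilon(\nu_\epsilon-1).
\]
Since $\prod_{p\mid N}(1+1/p)\le k+1$, it follows from \eqref{eq:lambda} that $2^k\rho^2\ll k\mu$. Lemma \ref{lem:pairs} then bounds the expectation of the right-hand side by $O(Rk4^{-J}\mu^2)$. Hence
\[
\E Z_\epsilon=\exp\Bigl(-2^{-J}\lambda^+\int u\,d\xi\,d\varpi\Bigr)+O(Rk4^{-J}\mu^2).
\]
Insert this into \eqref{eq:factor} and use $2^J\ge k^2$. Replacing $\lambda^+$ by $\lambda$ costs a further $O(\eta\mu)$.
\end{proof}

\section{Forms in a single class}
\subsection{Frames and orbits}
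Let $\Gamma\subset\SL_3(\Z)$ be the principal congruence subgroup of level $q$, and let $\mathcal X=\Gamma\backslash\SL_3(\R)$. If $m$ is a frame of $Q$ and $\gamma\in\SL_3(\Z)$, then $\gamma m$ is a frame of $Q\circ\gamma^{-1}$.

\begin{construction}\label{con:orbit}
Let $Y\subset\mathcal X$ be the $G_0$-orbit of a frame of $Q$. Choose $M$ as in Lemma \ref{lem:param}, so that $Y$ consists of the points
\[
y=\Gamma m,\qquad m=\Delta^{-1/3}M\iota(g)^{-1},\qquad g\in\SL_2(\R).
\]
Let $K\subset\SL_2(\widehat\Z)$ be the principal congruence subgroup of level $q\Delta$. For $h\in K$, the matrix $M\iota(h)M^{-1}$ is integral and congruent to $1$ modulo $q$. So $\Pi$ is left $K$-invariant, and $y$ depends only on the image of $g$ in
\[
\SL_2(\R)/(\SL_2(\Z)\cap K)=K\backslash\SL_2(\A)/\SL_2(\Q).
\]
The equality is strong approximation. Thus $Y$ is a closed orbit of finite volume, and its invariant probability measure $dy$ is the image of the measure used in \S3.

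Put $\widetilde\Pi(y)=\lambda^{1/2}\Pi(g)$, where the scaling acts on $\xi$. This depends only on $y$. Indeed, it consists of the pairs $(\xi,x\bmod q)$ such that
\begin{equation}\label{eq:x}
x=\lambda^{-1}\Delta^{1/3}\,m\varphi_0(\xi)
\end{equation}
is a primitive integral vector.
\end{construction}

The process $\widetilde\Pi$ has intensity $d\xi\,d\varpi$ and satisfies $\widetilde\Pi(y\iota(g)^{-1})=g\widetilde\Pi(y)$. For $m\in\SL_3(\R)$ put
\[
a(m)=\area\{\xi:\|m\varphi_0(\xi)\|\le1\},\qquad\psi_m(\xi)=a(m)\|m\varphi_0(\xi)\| .
\]
The set $\{\psi_m\le t\}$ has area $t$. If $m$ is a frame of $Q$, then \eqref{eq:x} and the second part of Lemma \ref{lem:intensity} show that
\begin{equation}\label{eq:c}
c(Q)=\lambda\Delta^{-1/3}a(m),\qquad c(Q)H(x)=\psi_m(\xi).
\end{equation}
They also show that $dt\,d\tau_Q$ is the image of $d\xi\,d\varpi$ under $(\xi,e)\mapsto(\psi_m(\xi),[m\varphi_0(\xi)],e)$. Let $u_m$ be the composite of this map with a test function $f$, and write $Z_u(y)=\prod_{\widetilde\Pi(y)}(1-u)$. Then
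\begin{equation}\label{eq:D}
\mathcal D_f(Q)=Z_{u_m}(\Gamma m)-\exp\Bigl(-\int u_m\,d\xi\,d\varpi\Bigr).
\end{equation}

Fix a Haar measure on $\SO(Q_0)(\R)$. It induces a measure on the set $\mathcal M$ of all frames of the forms in a class $\mathcal C$. We define $\vol\mathcal C$ to be the measure of $\SL_3(\Z)\backslash\mathcal M$. The space $\Gamma\backslash\mathcal M$ is a union of $O_q(1)$ orbits $Y$, of total measure $O_q(\vol\mathcal C)$. The residue $Q\bmod q$ is constant on each of them.

Given $w\in C_c(\mathcal V)$, choose $F\in C_c(\SL_3(\R))$ whose integral over $m\SO(Q_0)(\R)$ is $w(Q_0\circ m^{-1})$. We can take $F\ge0$ if $w\ge0$. For a function $\beta$ on $\mathcal C$, which we also regard as a function of the frame, unfolding gives
\begin{equation}\label{eq:unfold}
\sum_{Q\in\mathcal C}w(\Delta^{-1/3}Q)\beta(Q)=\sum_{Y\subset\Gamma\backslash\mathcal M}\vol(Y)\int_Y\sum_{\Gamma m=y}F(m)\beta(m)\,dy .
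\end{equation}
The function $y\mapsto\sum_{\Gamma m=y}F(m)$ lies in $C_c(\mathcal X)$. Taking $\beta=1$ we obtain
\begin{equation}\label{eq:count}
\sum_{Q\in\mathcal C}w(\Delta^{-1/3}Q)\ll_w\vol\mathcal C .
\end{equation}
If $w$ is non-negative and non-zero, then Theorem \ref{thm:MS} gives the reverse bound in \eqref{eq:count} for all large $\Delta$.

\subsection{Independence from the coefficients}
We say that a sequence of classes, or of their orbits, is \emph{highly split} if $R_i/\omega(N_i)\to0$. This forces $\omega(N_i)\to\infty$.

\begin{proposition}\label{prop:indep}
Let $Y_i$ be a highly split sequence. Let $\Phi\in C_c(\mathcal X)$, and let $u:\mathcal E\to[0,1]$ be measurable with bounded support. Then
\[
\int_{Y_i}\Phi(y)\Bigl(Z_u(y)-\exp\Bigl(-\int u\,d\xi\,d\varpi_i\Bigr)\Bigr)dy\longrightarrow0 .
\]
\end{proposition}
\begin{proof}
We may assume that $\Phi$ is real with $|\Phi|\le1$. By passing to subsequences we may also assume that $\varpi_i$ converges to some $\varpi$. Put $z=\exp(-\int u\,d\xi\,d\varpi)$.

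We have $\int|Z_u-Z_{u'}|\,dy\le\int|u-u'|\,d\xi\,d\varpi_i$. It therefore suffices to treat functions $u$ supported in $|\xi_1|\le\rho$, $\rho^{-1}\le|\xi_2|\le\rho$ for some $\rho$. Let $h$ be the shear $(\xi_1,\xi_2)\mapsto(\xi_1+3\rho^2\xi_2,\xi_2)$. The functions $u\circ h^j$, for $j\in\Z$, have disjoint supports.

Fix $T\ge2$, and for $1\le j\le T$ put $Z^{(j)}(y)=Z_u(y\iota(h)^{-j})=Z_{u\circ h^j}(y)$. A monomial $\prod_j(Z^{(j)})^{r_j}$ is equal to $Z_{u'}$, where
\[
u'=\sum_j\bigl(1-(1-u)^{r_j}\bigr)\circ h^j .
\]
By Proposition \ref{prop:poisson} its mean tends to $\prod_j\exp(-\int(1-(1-u)^{r_j})\,d\xi\,d\varpi)$. Hence $(Z^{(1)},\dots,Z^{(T)})$ converges in law to a vector of independent variables, with values in $[0,1]$ and mean $z$.

Let $\varepsilon>0$. By Theorem \ref{thm:MS}, there is a compact set $\mathcal K\subset\mathcal X$ whose measure on $Y_i$ exceeds $1-\varepsilon$ for all large $i$. Conjugation by $\iota(h)^j$ expands distances near the identity by $O_\rho(T^4)$, and $\Phi$ is uniformly continuous. Cover $\mathcal K$ by balls whose radius is a small multiple of $T^{-4}$. This gives a set $\Sigma\subset[-1,1]^T$ of size $O_{\varepsilon,\rho,\Phi}(T^{32})$ with the following property: for each $y\in\mathcal K$, the sequence $(\Phi(y\iota(h)^{-j}))_j$ is uniformly within $\varepsilon$ of an element of $\Sigma$.

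The measure $dy$ is invariant, so
\begin{align*}
\Bigl|\int_{Y_i}\Phi\cdot(Z_u-z)\,dy\Bigr|
&=\Bigl|\int_{Y_i}\frac1T\sum_{j=1}^T\Phi(y\iota(h)^{-j})\bigl(Z^{(j)}(y)-z\bigr)dy\Bigr|\\
&\le2\varepsilon+\int_{Y_i}\max_{s\in\Sigma}\Bigl|\frac1T\sum_{j=1}^Ts_j\bigl(Z^{(j)}(y)-z\bigr)\Bigr|dy .
\end{align*}
As $i\to\infty$, the last integral tends to the same expression for independent variables. By Hoeffding's inequality and a union bound, that expression is $O_{\varepsilon,\rho,\Phi}(\sqrt{(\log T)/T})$. Now let $T\to\infty$, and then $\varepsilon\to0$.
\end{proof}

\begin{proposition}\label{prop:class}
Let $\mathcal C_i$ be a highly split sequence, $f$ a test function, and $w\in C_c(\mathcal V\times(\Z/q\Z)^6)$. Then
\[
\sum_{Q\in\mathcal C_i}w(\Delta_i^{-1/3}Q,Q\bmod q)\,\mathcal D_f(Q)=o(\vol\mathcal C_i).
\]
\end{proposition}
\begin{proof}
The residue $Q\bmod q$ is constant on each orbit. By \eqref{eq:D} and \eqref{eq:unfold}, it suffices to show that for fixed $F$ and every highly split sequence $Y_i$,
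\begin{equation}\label{eq:goal}
\int_{Y_i}\sum_{\Gamma m=y}F(m)\Bigl(Z_{u_m}(y)-\exp\Bigl(-\int u_m\,d\xi\,d\varpi_i\Bigr)\Bigr)dy\longrightarrow0 .
\end{equation}
For $m$ in the support of $F$, the functions $u_m$ are supported in a fixed disc. They depend continuously on $m$ in the supremum norm. By a partition of unity, write $F=\sum_lF_l$ with $\sum_l|F_l|=|F|$, in such a way that $\|u_m-u_{m_l}\|_\infty\le\varepsilon$ on the support of $F_l$, for some $m_l$.

Replace $u_m$ by $u_{m_l}$ in the term with index $l$. This changes the integrand by $O_{F,f}(\varepsilon(1+\nu(y)))$, where $\nu(y)$ is the number of points of $\widetilde\Pi(y)$ in the disc. The mean of $\nu$ is the area of the disc. Each of the finitely many resulting integrals tends to zero by Proposition \ref{prop:indep}. As $\varepsilon$ is arbitrary, \eqref{eq:goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
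If $\Delta$ is squarefree, then $b=\pm1$ in \eqref{eq:normal}. So there is a single class, that of $xz-\Delta y^2$. If $\omega(\Delta_i)\to\infty$, the result follows from Proposition \ref{prop:class} and the lower bound in \eqref{eq:count}.

Suppose instead that $\omega(\Delta_i)\le k$ along a subsequence. A lattice of covolume one has at most one pair of primitive vectors of length less than $1$. Using the lattices $\Lambda_\delta$ from Lemma \ref{lem:pairs}, with $S=\emptyset$ and $R=1$, we see that $\Pi(g)$ has at most $2^k$ points with $|\xi|<1$. The forms under consideration have frames $m$ in a fixed compact set, for which $\psi_m(\xi)\gg|\xi|^2$. Also $\lambda\ge3/\pi^2$. By \eqref{eq:c} there is therefore a fixed $t>0$ such that at most $2^k$ of the numbers $c(Q)H(x)$ lie in $[0,t]$. This excludes a Poisson limit.
\end{proof}

\subsection{All heights at once}
The next result needs no assumption on the discriminant.

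\begin{proposition}\label{prop:uniform}
Let $w\in C_c(\mathcal V)$ be non-negative. For every class $\mathcal C$ and every $C\ge1$,
\[
\sum_{\substack{Q\in\mathcal C\\ \text{\eqref{eq:uniform} fails}}}w(\Delta^{-1/3}Q)\ll_wC^{-2}\vol\mathcal C .
\]
\end{proposition}
\begin{proof}
Take $q=1$. By \eqref{eq:count} we may assume that $C$ is large. Let $F$ be as in \eqref{eq:unfold}, and let $\mathcal K$ be its support. For $y\in Y$, $m\in\mathcal K$ and $t\ge0$ put
\[
E(y;m,t)=\#\{\xi\in\widetilde\Pi(y):\psi_m(\xi)\le t\}-t .
\]
By \eqref{eq:c} and \eqref{eq:unfold}, it suffices to show that outside a set of $y$ of measure $O(C^{-2})$ we have $|E(y;m,t)|\le C(1+t)^{11/12}$ for all $m\in\mathcal K$ and all $t$.

Apply Lemma \ref{lem:eis} to the indicator function of $\psi_m(\lambda^{1/2}\xi(g,e_1))\le t$. With Lemma \ref{lem:intensity} this gives
\[
\int_Y|E(y;m,t)|^2\,dy\le2t .
\]
Let $T\ge1$ be a power of $2$, and put $\delta=T^{-1/12}$. Choose a $\delta$-net in $\mathcal K$, with $O(\delta^{-8})$ elements. If $m'$ is within $\delta$ of $m$, then $\psi_{m'}/\psi_m$ and its inverse are $1+O(\delta)$. Hence there is a collection of $O(\delta^{-9})$ sets $\{\psi_{m'}\le t'\}$, with $t'\ll T$, such that every set $\{\psi_m\le t\}$ with $m\in\mathcal K$ and $t\le2T$ lies between two of them whose areas differ by $O(\delta T)$.

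Fix a small constant $c>0$. By Chebyshev's inequality, we have $|E|\le cC\delta T$ for every set in the collection, outside a set of $y$ of measure
\[
\ll\delta^{-9}\,T\,(C\delta T)^{-2}=C^{-2}T^{-1/12}.
\]
For the remaining $y$ we get $|E(y;m,t)|\le(cC+O(1))T^{11/12}$ whenever $m\in\mathcal K$ and $t\le2T$. This is the required bound when $T\le1+t<2T$. Summing the exceptional measures over $T$ finishes the proof.
\end{proof}

\section{Counting}
\subsection{Volumes of classes}
Let $\mathrm d(R)$ be the number of divisors of $R$.

\begin{lemma}\label{lem:mass}
The classes of discriminant $\Delta$ satisfy
\[
\sum_{\mathcal C}\vol\mathcal C\ll\mathrm d(R)\,\kappa(N)\,\Delta .
\]
If $\Delta$ is squarefree, the two sides have the same order of magnitude.
\end{lemma}
\begin{proof}
Take $q=1$, and let $\mathcal M$ be the set of frames of all admissible forms of discriminant $\Delta$. Let $u\ge0$ be a function on $\R^2/\pm1$ of integral one. We compute in two ways the integral
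\[
I=\int_{\SL_3(\Z)\backslash\mathcal M}\ \sum_{\xi:\ m\varphi_0(\xi)\text{ primitive in }\Z^3}u(\xi)\,dm .
\]
By \eqref{eq:x} and Lemma \ref{lem:intensity}, we have $I=\Delta^{-1/3}\sum_Y\lambda_Y\vol(Y)$.

Alternatively, use $\SL_3(\Z)$ to move the primitive vector to $e_1$. Haar measure on $\SL_2(\R)$ is a constant times the product of Lebesgue measure on $\SL_2(\R)/U(\R)=\R^2\setminus0$ and on $U(\R)$. So $I$ is an absolute constant times the total length of the $U(\R)$-orbits in
\[
\operatorname{Stab}_{\SL_3(\Z)}(e_1)\backslash\{m\in\mathcal M:me_1=e_1\}.
\]
Using the stabilizer we put $Q$ in the shape \eqref{eq:normal} with $b>0$. Then $b^2\mid\Delta$, and the group that remains consists of the upper unitriangular integral matrices. With $t=\Delta^{1/3}/b$, the frame is given by
\[
m^{-1}(x,y,z)=\bigl(x+\alpha y+\beta z,\ t(y+\gamma z),\ z/t\bigr).
\]
The conditions $\alpha,\beta,\gamma\in[0,1)$ define a fundamental domain. We have $a'=b\alpha+2a\gamma$ and $a''=b\beta+a\gamma^2$. So for each $\gamma$ there are exactly $b^2$ pairs $(\alpha,\beta)$ for which $Q$ is integral. The flow of $U(\R)$ moves $\gamma$ with speed $t^{-2}$. Each $b$ therefore contributes length at most $b^2t^2=\Delta^{2/3}$. If $\Delta$ is squarefree, all these forms are primitive and equality holds.

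Thus $\sum_Y\lambda_Y\vol(Y)\ll\mathrm d(R)\Delta$, and this sum has order exactly $\Delta$ in the squarefree case. Now apply \eqref{eq:lambda}.
\end{proof}

We have $\kappa(p)=\frac12+O(1/p)$. The Selberg--Delange method \cite[Ch.~II.5]{Ten} gives the following for sums over squarefree $N$, uniformly for $\frac12\le z\le2$, with some $c_0>0$:
\begin{equation}\label{eq:SD}
\sum_{N\le X}\kappa(N)\sim\frac{c_0X}{\sqrt{\log X}},\qquad
\sum_{N\le X}\kappa(N)z^{\omega(N)}\prod_{p\mid N}\Bigl(1+\frac1p\Bigr)\ll X(\log2X)^{\frac z2-1}.
\end{equation}
For $R\le X$ we have $\log2X\ll\log(2X/R)\log2R$. Also, the sum of $\mathrm d(R)R^{-2/3}\log2R$ over powerful $R$ converges. Lemma \ref{lem:mass} therefore yields, for $X\ge2$ and $R_0\ge1$,
\begin{equation}\label{eq:total}
\sum_{\substack{\mathcal C:\ \Delta\le X\\ R\ge R_0}}\vol(\mathcal C)\,z^{\omega(N)}\prod_{p\mid N}\Bigl(1+\frac1p\Bigr)\ll R_0^{-1/3}X^2(\log X)^{\frac z2-1}.
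\end{equation}

\subsection{Smoothing the box}
Put $V_A=A^6/\sqrt{\log A}$. Let $\Omega$ be the set of indefinite real forms in $(-1,1)^6$ with $\Delta>0$. The following lemma recovers \eqref{eq:size}. Its upper bound is Serre's sieve argument \cite{Ser}.

\begin{lemma}\label{lem:box}
We have $\#\mathcal F(A)\asymp V_A$. For every $\varepsilon>0$ there is a $W\in C_c(\Omega)$ with $0\le W\le1$ such that, for large $A$,
\[
\sum_{Q\in\mathcal F(A)}\bigl(1-W(Q/A)\bigr)\le\varepsilon V_A .
\]
\end{lemma}
\begin{proof}
If $p$ exactly divides the discriminant of an admissible form $Q$, then \eqref{eq:normal} shows that $Q\bmod p$ is a product of linear forms over $\mathbb F_p$. A proportion $\frac1{2p}+O(p^{-2})$ of all forms modulo $p^2$ have $p\,\|\,\Delta$ and reduce to two conjugate lines. These residue classes are thus excluded. Apply Selberg's upper bound sieve with the odd primes up to $A^{1/100}$. For fixed $\eta>0$ and large $A$, every cube of side $\eta A$ then contains $O(\eta^6V_A)$ admissible forms, with an absolute constant. This gives the upper bound. The boundary of $\Omega$ is compact and has measure zero, so covering it with small cubes gives the last statement.

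For the lower bound, choose a non-zero $w\ge0$ in $C_c(\mathcal V)$ and an interval $[s_1,s_2]\subset(0,\infty)$ such that $s^{1/3}\operatorname{supp}w\subset\Omega$ for all $s$ in it. Sum the lower bound in \eqref{eq:count} over the squarefree $\Delta\in[s_1A^3,s_2A^3]$. By Lemma \ref{lem:mass} and \eqref{eq:SD}, the result is $\gg V_A$.
\end{proof}

\subsection{Proofs of the main results}
Fix $\varepsilon>0$ and take $W$ from Lemma \ref{lem:box}. If $W(Q/A)\ne0$, then $s=\Delta/A^3$ lies in a fixed compact subset of $(0,\infty)$, and $\Delta^{-1/3}Q$ lies in a fixed compact subset of $\mathcal V$. By \eqref{eq:count}, a class $\mathcal C$ contains $O_W(\vol\mathcal C)$ such forms. By \eqref{eq:total}, the classes which occur have total volume $O_W(V_A)$.

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
Since $|\mathcal D_f|\le1$, inserting the weight $W(Q/A)$ changes the sum by $O_\Theta(\varepsilon V_A)$. By \eqref{eq:total} with $z=1$, we can choose $R_0$ such that the classes with $R\ge R_0$ contribute at most $\varepsilon V_A$.

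On a class with $\Delta=sA^3$, the weight is $w_s(\Delta^{-1/3}Q,Q\bmod q)$, where
\[
w_s(Q',r)=W(s^{1/3}Q')\,\Theta(s^{1/3}Q',r).
\]
The functions $w_s$ are supported in a common compact set and form a compact family in the supremum norm. By \eqref{eq:count}, Proposition \ref{prop:class} therefore holds uniformly in $s$. So there is a $k_0$ such that the classes with $R<R_0$ and $\omega(N)\ge k_0$ contribute at most $\varepsilon V_A$ in total.

Finally, \eqref{eq:total} with $z=\frac12$ shows that the classes with $\omega(N)<k_0$ contribute $O_{W,\Theta}(2^{k_0}A^6(\log A)^{-3/4})$, which is $o(V_A)$. As $\#\mathcal F(A)\gg V_A$ and $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:least}]
Take test functions $f_-\le\mathbf 1_{[0,t]}\le f_+$ which depend only on the first variable. The indicator function of $c(Q)H_{\min}(Q)>t$ lies between $\prod_x(1-f_+(c(Q)H(x)))$ and $\prod_x(1-f_-(c(Q)H(x)))$. By Theorem \ref{thm:poisson}, the means of these products tend to $\exp(-\int f_+)$ and $\exp(-\int f_-)$. Both integrals can be taken arbitrarily close to $t$.
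\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Sum Proposition \ref{prop:uniform} over the classes which occur. The number of $Q\in\mathcal F(A)$ for which \eqref{eq:uniform} fails is then at most $\varepsilon V_A+O_W(C^{-2}V_A)$. Take $C$ large and use $\#\mathcal F(A)\gg V_A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:size}]
If $W(Q/A)\ne0$, then \eqref{eq:c} gives $c(Q)\asymp_W\lambda/A$. By \eqref{eq:total} with $z=1$, both $R$ and $\prod_{p\mid N}(1+1/p)$ are bounded in terms of $\varepsilon$, apart from $O(\varepsilon V_A)$ forms. For the remaining forms, \eqref{eq:lambda} gives $c(Q)\asymp_\varepsilon2^{\omega(\Delta)}/A$. The first statement now follows from Theorem \ref{thm:least}.

Fix a small $\delta>0$, and apply \eqref{eq:total} with $z=1\pm\delta$. For these values $z\log z-z+1>0$. Markov's inequality then shows that only $o(V_A)$ forms with $W(Q/A)\ne0$ satisfy
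\[
\bigl|\omega(N)-\tfrac12\log\log A\bigr|>\tfrac\delta2\log\log A .
\]
Together with the bound for $R$, this shows that $\omega(\Delta)=(\frac12+o(1))\log\log A$ for almost all $Q\in\mathcal F(A)$. The second statement follows from the first.
\end{proof}

\begin{thebibliography}{EMV}
\bibitem[BLS]{BLS} T. Browning, P. Le Boudec and W. Sawin, \emph{The Hasse principle for random Fano hypersurfaces}, Ann. of Math. 197 (2023).
\bibitem[Cas]{Cas} J. W. S. Cassels, \emph{Bounds for the least solutions of homogeneous quadratic equations}, Proc. Cambridge Philos. Soc. 51 (1955); addendum, 52 (1956).
\bibitem[EJ1]{EJ1} A.-S. Elsenhans and J. Jahnel, \emph{On the smallest point on a diagonal quartic threefold}, J. Ramanujan Math. Soc. 22 (2007).
\bibitem[EJ2]{EJ2} A.-S. Elsenhans and J. Jahnel, \emph{On the smallest point on a diagonal cubic surface}, Experiment. Math. 19 (2010).
\bibitem[EMV]{EMV} M. Einsiedler, G. Margulis and A. Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. 177 (2009).
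\bibitem[Fur]{Fur} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory 1 (1967).
\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).
\bibitem[Gri]{Gri} B. Grigelionis, \emph{On the convergence of sums of random step processes to a Poisson process}, Theory Probab. Appl. 8 (1963).
\bibitem[HB]{HB} D. R. Heath-Brown, \emph{The distribution of rational points on conics}, Acta Arith. 209 (2023).
\bibitem[Hoo]{Hoo} C. Hooley, \emph{On ternary quadratic forms that represent zero. II}, J. Reine Angew. Math. 602 (2007).
\bibitem[Iwa]{Iwa} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.
\bibitem[KL]{KL} P. Kurlberg and S. Lester, \emph{Poisson spacing statistics for lattice points on circles}, arXiv preprint (2021).
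\bibitem[LB]{LB} P. Le Boudec, \emph{Height of rational points on random Fano hypersurfaces}, Algebra Number Theory 15 (2021).
\bibitem[MS]{MS} S. Mozes and N. Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).
\bibitem[MSt]{MSt} J. Marklof and A. Str\"ombergsson, \emph{Power-law distributions for the free path length in Lorentz gases}, J. Stat. Phys. 155 (2014).
\bibitem[Pey]{Pey} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. 79 (1995).
\bibitem[Ser]{Ser} J.-P. Serre, \emph{Sp\'ecialisation des \'el\'ements de $\mathrm{Br}_2(\Q(T_1,\dots,T_n))$}, C. R. Acad. Sci. Paris S\'er. I Math. 311 (1990).
\bibitem[Sie]{Sie} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. 46 (1945).
\bibitem[Ten]{Ten} G. Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, 3rd ed., Amer. Math. Soc., 2015.
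\end{thebibliography}
\end{document}
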